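# Quasi-isometric rigidity of Outer space and of its metric completion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge3$. We prove that every quasi-isometry of Outer space with the Lipschitz metric, and every quasi-isometry of its metric completion, is at bounded distance from a unique element of $\mathrm{Out}(F_n)$. For the symmetrized metric, we prove that the same is true on reduced Outer space and false on the full Outer space.

## 1. Introduction

Fix $n\ge 3$, and put $F=F_n$ and $G=\mathrm{Out}(F)$. Let $X$ be Outer space, the space of marked metric graphs of volume one [CV]. Let $Y\subset X$ be reduced Outer space, which consists of the graphs without separating edges. Writing $\ell_x$ for translation length, put
$$\Lambda(x,y)=\sup_{g\neq1}\frac{\ell_y(g)}{\ell_x(g)},\qquad d=\log\Lambda,\qquad D(x,y)=\max\{d(x,y),d(y,x)\}.$$

**Known results.** Francaviglia and Martino [FM2] proved that $G$ is the isometry group of $X$, for both the Lipschitz metric and its symmetrization. Algom-Kfir [AK] identified the forward completion $\hat X$ of $(X,d)$ with the space of very small trees with trivial arc stabilizers and quotient volume one. She showed that isometries extend to $\hat X$ and deduced $\mathrm{Isom}(X,d)=G$. Horbez [Ho] computed the horoboundary and related it to $\hat X$. Steinhart [St] proved that $G$ is also the isometry group of $Y$.

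These rigidity theorems concern exact isometries. Quasi-isometric rigidity is known for Teichmüller space with the Teichmüller metric, by Eskin–Masur–Rafi [EMR] and Bowditch [Bo]. To my knowledge it was not known for Outer space, even for maps that preserve distances up to an additive constant.

**New results.** Let $\rho:[0,\infty)\to[0,\infty)$ be nondecreasing, and put $\rho(\infty)=\infty$. A self-map $f$ is a *$\rho$-equivalence for $d$* if there is a self-map $\bar f$ such that

- $d(fx,fy)$ and $d(\bar fx,\bar fy)$ are at most $\rho(d(x,y))$, and
- $f\bar f$ and $\bar ff$ move every point a $D$-distance at most $\rho(0)$.

Replacing $d$ by $D$ defines $\rho$-equivalences for $D$. Every quasi-isometry is a $\rho$-equivalence with $\rho$ affine. An equivalence for $d$ is also one for $D$. Symmetrizing by a sum instead of a maximum only changes $\rho$.

**Theorem A.** *For every $\rho$-equivalence $f$ of $(Y,D)$ there is a unique $\varphi\in G$ with $\sup_xD(fx,\varphi x)<\infty$. The supremum is bounded in terms of $n$ and $\rho$.*

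**Theorem B.** *The same holds for $\rho$-equivalences of $(X,d)$, and for $\rho$-equivalences of the completion $(\hat X,d)$.*

**Theorem C.** *There is a quasi-isometry of $(X,D)$ that is not at bounded distance from any element of $G$.*

Thus $G$ is the quasi-isometry group of $(X,d)$, $(\hat X,d)$, $(Y,d)$ and $(Y,D)$. By uniqueness, every quasi-action on one of these spaces is at bounded distance from an action through a homomorphism to $G$. These actions of $G$ are not cocompact, and we make no claim about quasi-isometries of the group $G$ itself.

**Method.** The thin part has unbounded geometry, and counting separated points shows that $f$ coarsely preserves volume entropy (§3). We then show that $f$ permutes the cusps of nonseparating free splittings (§4). Following Ivanov's classical strategy, we get an automorphism of a graph of splittings, which identifies $f$ on the thick part (§5). A winding number argument handles the thin part (§6).

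The only rigidity theorem we use is the following.

**Theorem (Pandit [P]).** *For $n\geq3$, $G$ is the automorphism group of the graph whose vertices are the nonseparating one-edge free splittings of $F$, two being adjacent when they are compatible, that is, have a common refinement.*

The letters $C,c$ and the symbols $\lesssim,\asymp$ refer to positive constants that depend only on $n$ and $\rho$, unless we say otherwise. Subscripts indicate further dependence.

## 2. Preliminaries

A *free $B$-tree* is a simplicial metric tree with a free minimal isometric action of a free group $B$ of rank between $2$ and $n$. We write $v(T)$ for its covolume, $\sigma(T)$ for its systole, and $h(T)$ for its volume entropy, the exponential growth rate of an orbit. A *splitting* means a one-edge free splitting of $F$, with edges of length one. We use the following standard facts.

**(F1)** For free $B$-trees, $\Lambda(T,T')$ is the least Lipschitz constant of an equivariant map $T\to T'$. We always choose such maps linear on edges. They are onto. The supremum is attained on a *candidate* of $T/B$: an embedded circle, figure eight or barbell [FM1]. The same holds when $T'$ is a splitting [AK].

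**(F2)** *Bounded cancellation* [BFH]. If $\psi:T\to T'$ is equivariant and $K$-Lipschitz, the image of a segment, ray or line lies within $Kv(T)$ of the geodesic with the same endpoints.

**(F3)** In a free action on a tree, the axes of noncommuting $a,b$ overlap in length at most $\ell(a)+\ell(b)$. So if $a$ and $b$ move each of two points by at most $s$, these points are within $3s$ of each other. Every point of $T$ is moved at most $2v(T)$ by the elements of some basis. Hence two equivariant $K$-Lipschitz maps $T\to T'$ differ by at most $6Kv(T)$.

**(F4)** A cyclically reduced loop of length $\ell$ crosses each oriented edge at most $\ell/\sigma$ times, so it has at most $6n\ell/\sigma$ edges.

Let $\mathcal R\subset Y$ be the $G$-orbit of roses with equal edge lengths. Each $D$-ball meets $\mathcal R$ in a finite set. By (F4), $x$ is within $C_{\sigma(x)}$ of the point of $\mathcal R$ obtained by collapsing any maximal tree. Also, every $x\in Y$ is joined to $\mathcal R$ by $\lesssim 1+\log(1/\sigma(x))$ steps in $Y$ of bounded $D$-length. To see this, add $2^j\sigma(x)$ to all edge lengths and renormalize, for $j=0,1,\dots$.

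**(F5)** The splitting $P$ dual to an edge $e$ of $x$ satisfies $\Lambda(x,P)\le1/|e|$, and the longest edge has length at least $1/3n$. If $P$ is any splitting with $\Lambda(x,P)\le K$, then by Serre's lemma the group of a connected subgraph of volume less than $1/4K$ is elliptic in $P$. Finally, suppose the vertex groups of $P$ are elliptic in $P'$. If $P$ is separating, or both are nonseparating, then $P=P'$.

### Counting

**Lemma 2.1.** *Let $T$ be a free $B$-tree with invariants $v,\sigma,h$.*

*(a) For $w,w'\in T$, at most $e^{10h(s+3v)}$ elements $a\in B$ satisfy $d_T(w,aw')\le s$.*

*(b) We have $10hv\ge\log(1+v/\sigma)\ge\log2$. Hence $1+\log(1/\sigma)=o(h)$, uniformly, as $v\to0$.*

*(c) Let $v\le1/20$ and $N=\lceil e^{h/40}\rceil$. Given $m\in T$ and a direction at $m$, there is a map $\iota$ from the vertices of the rooted $N$-ary tree to $T$ that sends the root to $m$, sends vertices of depth $k$ to points at distance $k$ in that direction, and satisfies*
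$$\mathrm{dist}(a,b)-1\le d_T(\iota a,\iota b)\le\mathrm{dist}(a,b).$$

*Proof.* Fix a branch point $w_0$, and let $\nu$ be the number of points of $Bw_0$ within $3v$ of $w_0$. The orbit is $v$-dense. Subdividing geodesics shows that at most $\nu^{\lceil s/v\rceil}$ orbit points lie within $s$ of $w_0$.

Given a direction at a point $m$, travel $5v$ in that direction and choose an orbit point within $v$. Its $3v$-ball contains $\nu$ branch points, all in that direction and within $9v$ of $m$. As $T$ has no leaves, the direction contains at least $\nu$ points at distance $10v$. By iteration it contains at least $\nu^{\lfloor s/10v\rfloor}$ points at distance $s$. The two counts give
$$hv\le\log\nu\le10hv,$$
and (a) follows. Some shortest element has its axis within $v$ of $w_0$. Its powers give $\nu\ge1+v/\sigma$, which proves (b).

For (c), every direction contains at least $\nu^{1/40v}\ge e^{h/40}$ points at distance $1/2$. Choose $N$ of them and prolong the corresponding geodesics to length one. Repeat at each endpoint, in a direction pointing away from $m$. ∎

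**Lemma 2.2.** *The free $B$-trees whose length functions are within a factor $K$ of that of $T$ can be divided into at most $\exp(C_Kh(T)v(T))$ classes, in each of which length functions differ by a factor at most $2$.*

*Proof.* Such a tree $T'$ has covolume at most $Kv$ and systole at least $\sigma/K$. A maximal tree of $T'/B$ gives a basis that moves a point of $T$ by at most $2K^2v$. After conjugation, it moves $w_0$ by at most $(2K^2+2)v$. By Lemma 2.1(a) there are at most $\exp(C_Khv)$ such bases. Each arises from boundedly many marked graphs.

Record the marked graph, and the edge lengths rounded down to multiples of $\sigma/6nK$. By Lemma 2.1(b) there are at most $\exp(C_Khv)$ records. By (F4), trees with the same record have length functions within a factor $2$. ∎

**Lemma 2.3.** *Let $\Gamma_0$ be a subgraph of $x\in X$ containing all vertices, and suppose the other edges have length at least $\lambda$. Then*
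$$h(x)\le C_\lambda\big(1+\log(1/\sigma(x))+\max\nolimits_H h(H)\big),$$
*where $H$ ranges over the components of $\Gamma_0$ of rank at least two, and an empty maximum is zero. The logarithm can be omitted if no component has rank one.*

*Proof.* Since $h(x)\le\log\nu$, it suffices to count reduced loops of length at most $3$ at a vertex. Such a loop crosses at most $3/\lambda$ edges outside $\Gamma_0$. Each remaining subpath has, given its endpoints, at most $1$, $C/\sigma(x)$ or $e^{60h(H)}$ possibilities, according as its component $H$ has rank $0$, $1$ or at least $2$. ∎

### Attaching points

Suppose that collapsing connected proper subgraphs $H\subset x$ and $H'\subset x'$ gives the same non-metric $F$-tree, with vertex group $B$ of rank at least two. Subdivision vertices are allowed. Let $T,T'$ be the $B$-invariant lifts of $H,H'$. Choose representatives $e_i$ of the $B$-orbits of edges at the collapsed vertex. Let $p_i\in T$ and $p_i'\in T'$ be their attaching points.

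**Lemma 2.4.** *Let $\psi:T\to T'$ be equivariant and $K$-Lipschitz, and put $s=\max_i d_{T'}(\psi p_i,p'_i)$.*

*(a) We have $s\le24\max\{\Lambda(x,x'),K\operatorname{vol}H\}$.*

*(b) Suppose the edges outside $H$ that meet $H$ have length at least $\lambda$ in $x$, and every other edge outside $H$ is at most $K$ times as long in $x'$ as in $x$. Then $\Lambda(x,x')\le\max\{K,(1+2s)/\lambda\}$.*

*Proof.* For (b), extend $\psi$ equivariantly and linearly over the other edges.

For (a), choose noncommuting $a_1,a_2\in B$ moving $p_i$ by at most $2\operatorname{vol}H$. A reduced path of length at most $2$ leaves $H$ along $e_i$ and returns to $H$. Its lift ends on another translate of $T$. Choose $b\ne1$ that stabilizes this translate and moves the endpoint by at most $2$. Then $\ell_x(a_jb)\le8$.

In the collapsed tree, the axis of $a_jb$ crosses $e_i$ and $a_je_i$ consecutively. Hence
$$d_{T'}(p_i',a_jp_i')\le\ell_{x'}(a_jb)\le8\Lambda(x,x').$$
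Each $a_j$ moves $\psi p_i$ by at most $2K\operatorname{vol}H$. Now apply (F3). ∎

### Cusps

Let $S$ be a nonseparating splitting. Its vertex group $A$ has rank $n-1\geq2$. The *cusp* $Y_S(\delta)$ is the set of $x\in Y$ with an edge of length at least $1-\delta$ dual to $S$. Every point of $Y$ is within $C+\log(1/\delta)$ of some $Y_S(\delta)$: shrink all its edges except the longest.

**Lemma 2.5.** *Let $x\in Y_S(\delta)$ and $x'\in X$ satisfy $\delta_1:=\Lambda(x,x')\delta<1$. Then $A$ is the group of a core subgraph of $x'$ of volume at most $\delta_1$. Its complement is either an edge dual to $S$, or a separating edge followed by a loop dual to $S$. In particular, $x'\in Y_S(\delta_1)$ if $x'\in Y$.*

*Proof.* An optimal map sends the $A$-subgraph of $x$ onto a connected set of length at most $\delta_1<1$. Its fundamental group is a proper free factor containing $A$, so it equals $A$. Collapsing its core leaves a graph of rank one whose other vertices have valence at least three. This gives the two possibilities. ∎

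A point $x\in Y_S(1/20)$ is described by its minimal $A$-subtree $T_x$ and two attaching points $p(x),q(x)\in T_x$. Lemma 2.4 applies to any two such points, with $\lambda=1/2$. By Lemma 2.3, $h(x)\asymp h(T_x)$.

Replacing $p(x),q(x)$ by points of their $A$-orbits gives a point of $Gx$, which we call a *twist* of $x$. If $s$ is the larger of the two distances between corresponding attaching points of twists $z,z'$, then
$$s/24\le\Lambda(z,z')\le2+4s.\tag{1}$$

## 3. Entropy is coarsely preserved

In §§3–6, $f$ is a $\rho$-equivalence of $(Y,D)$.

**Proposition 3.1.** *For $x\in Y$ we have $h(fx)\asymp h(x)$ and $\log(1/\sigma(fx))\lesssim1+\log(1/\sigma(x))$.*

*Proof.* Moving a bounded $D$-distance changes entropy by a bounded factor, so we may assume $x\in Y_S(1/20)$. Lemma 2.1(c) gives $N\ge e^{ch(x)}$ points of $Ap(x)$ that lie within $k+1$ of $p(x)$ and are pairwise at least $2k-2$ apart.

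Take $k$ large in terms of $\rho$. By (1), the images of the corresponding twists lie within $C$ of $fx$ and are pairwise more than $\log2$ apart. Lemma 2.2, with $B=F$, gives $N\le e^{Ch(fx)}$. Thus $h(x)\lesssim h(fx)$. Applying this to $\bar f$ gives the reverse inequality.

By Lemma 2.1(b), the systole is therefore bounded below on $f(\mathcal R)$. The second assertion follows by applying $f$ to the chain from $x$ to $\mathcal R$ described after (F4). ∎

## 4. Cusps go to cusps

A cusp has two attaching points that move in highly branching trees. We show that any other region that could be its image has three, and that three do not fit into two.

**Proposition 4.1.** *For every $\delta'>0$ there is $\delta=\delta(n,\rho,\delta')>0$ such that $f(Y_S(\delta))\subset\bigcup_{S'}Y_{S'}(\delta')$ for all $S$.*

*Proof.* Suppose not. There are $\rho$-equivalences $f_k$ and points $x_k\in Y_S(\delta_k)$, with $\delta_k\to0$, such that all edges of $y_k=f_kx_k$ are shorter than $1-\delta'$. Compose with elements of $G$ and pass to a subsequence, so that the $y_k$ have the same marked graph and their edge lengths converge.

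Let $\Gamma_0$ consist of the vertices and the edges whose lengths tend to zero. Call the other edges *long*. Put $T_k=T_{x_k}$ and $h_k=h(T_k)$. In this proof constants may depend on the sequence, but not on $k$.

*Step 1: three attaching points.* By Proposition 3.1 and Lemma 2.1(b), we have $h(y_k)\asymp h_k$ and $1+\log(1/\sigma(y_k))=o(h_k)$. By Lemma 2.3, after passing to a subsequence, some component $H$ of $\Gamma_0$ has rank at least two and entropy $\gtrsim h_k$.

There are at least two long edges, and none is separating. So at least two long half-edges are attached to $H$. If there are exactly two, one of them belongs to an edge $e$ leading to another component of $\Gamma_0$. Another long edge is attached to that component. Slide its end across the component and along $e$ to $H$. This moves $y_k$ a bounded $D$-distance, to a point of $X$.

We now have three long half-edges at $H$. Let $p_1,p_2,p_3$ be their attaching points, and let $B=\pi_1H$. Apply Lemma 2.1(c) to the minimal $B$-subtree. It gives $N\ge e^{ch_k}$ and points $p_i(j,s)\in Bp_i$, for $1\le j\le N$ and integers $s\ge0$, such that

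- $p_i(j,0)=p_i$;
- $p_i(j,s)$ and $p_i(j,s+1)$ are at most $2$ apart;
- $p_i(j,s)$ and $p_i(j',s)$ are at least $2s-2$ apart if $j\ne j'$.

Fix a large integer $L$. Give the triangle $\Delta=\{r\in\mathbb R^3_{\ge0}:\sum r_i=L\}$ its standard triangulation with integer vertices. Let $\Delta_i$ be the side $r_i=0$.

For a vertex $r$ and $\omega\in\{1,\dots,N\}^3$, reattach the three half-edges at the points $p_i(\omega_i,r_i)$. This does not change the $G$-orbit, so the result is within $C$ of $Y$. Choose a point of $Y$ within that distance and apply $\bar f_k$. Call the outcome $z(r,\omega)$. By Lemma 2.4:

1. $z(r,\omega)$ does not depend on $\omega_i$ if $r_i=0$.
2. $D(z(r,\omega),z(r',\omega))\le C$ for adjacent $r,r'$. Hence all these points lie within $\log K_L$ of $x_k$, for some constant $K_L$.
3. If $r_i\ge L/3$ and $\omega_i\ne\omega'_i$, then $D(z(r,\omega),z(r,\omega'))\ge\xi(L)$, where $\xi(L)\to\infty$ as $L\to\infty$.

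*Step 2: maps to two trees.* Below, $o(1)$ refers to $k\to\infty$ with $L$ fixed. Every $z=z(r,\omega)$ lies in $Y_S(K_L\delta_k)$. Choose equivariant $K_L$-Lipschitz maps $\alpha_z:T_k\to T_z$ and $\beta_z:T_z\to T_k$. Put $P_\omega(r)=\beta_zp(z)$. By Lemma 2.4 this point is within $24K_L$ of $p(x_k)$.

Extend $P_\omega$ to a continuous map $\Delta\to T_k$ that is linear on edges and sends each small triangle into the convex hull of the images of its vertices. Define $Q_\omega$ in the same way using $q$. On $\Delta_i$, both maps are independent of $\omega_i$.

Let $z'=z(r',\omega)$, where $r'$ is equal or adjacent to $r$. By (F3), $\alpha_z\beta_{z'}$ is within $o(1)$ of a $C$-Lipschitz equivariant map $T_{z'}\to T_z$. By Lemma 2.4, it therefore sends $p(z')$ to within $C$ of $p(z)$. Now (F2) gives, for large $k$ and every point $r^*$ of a small triangle containing $r$,
$$d_{T_z}(\alpha_zP_\omega(r^*),p(z))\le C,\qquad d_{T_z}(\alpha_zQ_\omega(r^*),q(z))\le C.\tag{2}$$
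Here $C$ does not depend on $L$.

*Step 3: an overlap point.* We claim that some $r^*\in\Delta$ satisfies
$$P_\omega(r^*)\in\bigcap\nolimits_iP_\omega(\Delta_i),\qquad Q_\omega(r^*)\in\bigcap\nolimits_iQ_\omega(\Delta_i).$$
The argument is of Knaster–Kuratowski–Mazurkiewicz type. The three subtrees $P_\omega(\Delta_i)$ meet pairwise, so their intersection $J$ is nonempty. Each component of $T_k\setminus J$ misses one of them, since otherwise all three would contain an initial segment of that component. Label each component by one such index $i$. Do the same for $Q_\omega$.

Let $O_i\subset\Delta$ be the open set on which at least one of the two maps takes a value labelled $i$. Then $O_i\cap\Delta_i=\emptyset$ and $O_1\cap O_2\cap O_3=\emptyset$. If the claim fails, the $O_i$ cover $\Delta$. A subordinate partition of unity then gives a map $\Delta\to\partial\Delta$ that preserves each side. It has degree one on $\partial\Delta$, which is impossible.

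*Step 4: pigeonhole.* For each $\omega$, choose such an $r^*$, a vertex $r$ of a small triangle containing it, and an index $i$ with $r_i\ge L/3$. The trees $P_\omega(\Delta_i)$ and $Q_\omega(\Delta_i)$ have $1/K_L$-nets with at most $C_L$ points. Choose and enumerate these nets independently of $\omega_i$. Colour $\omega$ by

- the pair $(r,i)$;
- the indices of net points within $1/K_L$ of $P_\omega(r^*)$ and $Q_\omega(r^*)$;
- the class of $T_{z(r,\omega)}$ in Lemma 2.2, applied to $T_k$ and $K_L$.

There are at most $C_L\exp(C_Lh_k\delta_k)$ colours, which is less than $N$ for large $k$. So some colour occurs more than $N^2$ times. Two triples $\omega,\omega'$ of that colour then differ exactly in coordinate $i$.

Put $z=z(r,\omega)$ and $z'=z(r,\omega')$. There is a $2$-Lipschitz equivariant map $\psi:T_z\to T_{z'}$, and $\psi\alpha_z$ is within $o(1)$ of $\alpha_{z'}$. The two overlap points have $P$-images within $2/K_L$ of each other, and likewise $Q$-images. By (2), $\psi$ sends $p(z),q(z)$ to within $C$ of $p(z'),q(z')$. Lemma 2.4, applied in both directions, gives $D(z,z')\le C$ with $C$ independent of $L$. For large $L$ this contradicts property 3. ∎

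Let $\mathcal R(S)$ be the set of roses in $\mathcal R$ with a petal dual to $S$.

**Corollary 4.2.** *There is a self-map $f_*$ of the set of nonseparating splittings such that $f(Y_S(\delta))\subset Y_{f_*S}(\delta')$ whenever $\delta$ is small in terms of $n,\rho,\delta'$. Moreover, $f(\mathcal R(S))$ lies in the $C$-neighbourhood of $\mathcal R(f_*S)$.*

*Proof.* Any point of $Y_S(\delta)$ can be moved continuously in $Y_S(\delta)$ to a rose whose $S$-petal has length $1-\delta$ and whose other petals are equal. These roses form one orbit of $\mathrm{Stab}(S)$. Write $F=A*\langle t\rangle$. The stabilizer is generated by the Nielsen automorphisms of $A$, by $t\mapsto t^{-1}$, and by $t\mapsto at$ for basis elements $a$ of $A$. Each moves the standard such rose a distance bounded independently of $\delta$.

So $Y_S(\delta)$ is connected by steps of uniformly bounded length. By Lemma 2.5, if $\delta'$ is small, the splitting $S'$ in Proposition 4.1 cannot change along such steps. This defines $f_*S$.

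Now fix $\delta'$ and $\delta$. A point of $\mathcal R(S)$ is within $C$ of $Y_S(\delta)$. By Proposition 3.1, its image is within $C$ of a point of $Y_{f_*S}(\delta')$ whose systole is bounded below. In that graph, collapse a maximal tree avoiding the edge dual to $f_*S$. ∎

## 5. Rigidity on the thick part

Criteria like the next one appear in work of Horbez–Wade [HW] and Guirardel–Horbez [GH]. We prove the version we need. Its converse direction is Hatcher's sphere surgery [Ha], written in terms of ends.

**Lemma 5.1.** *All splittings in this statement are nonseparating.*

*(a) If $S'$ has finite orbit under $\mathrm{Stab}(S)$, then $S'=S$.*

*(b) Distinct $S_1,S_2$ are compatible if and only if no third splitting has finite orbit under $\mathrm{Stab}(S_1)\cap\mathrm{Stab}(S_2)$.*

*Proof.* In (a), put $Q=S$. If $S_1,S_2$ are compatible, let $Q$ be their two-edge refinement. Its quotient is a rose or a circle, and its vertex groups are nontrivial because $n\ge3$ and $S_1\neq S_2$. Suppose $S'$ has finite orbit under the relevant stabilizer.

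For a vertex $w$ of $Q$, an edge $e$ at $w$, and $1\ne b\in F_w$, the stabilizer contains a twist $\tau$. It has the form $t\mapsto bt$ for a suitable stable letter $t$. It is realized by an isometry of $Q$ that sends $e$ to $be$ and fixes the edges at $w$ outside $F_we$.

The numbers $\ell_{S'}(b^kt)$ are bounded, so $b$ is elliptic in $S'$. Indeed, otherwise the axes of the noncommuting elements $b$ and $t^{-1}bt$ would have bounded overlap, and these numbers would grow linearly. So each vertex group of $Q$ fixes a unique vertex of $S'$. By (F5), this proves (a).

In (b) we obtain a canonical equivariant map $Q\to S'$, linear on edges. It intertwines the isometries induced by any twist that fixes $S'$. If it collapses an edge, then $S'\in\{S_1,S_2\}$ by (F5).

Otherwise it is locally injective. Edges at $w$ in the same $F_w$-orbit cannot fold, since edge stabilizers in $S'$ are trivial. If edges $e,e'$ in different orbits fold, apply a power $\tau^k$ that fixes $S'$. Then $b^ke$ folds with $e'$, hence with $e$, which we have just excluded. The map is thus a homeomorphism. This is impossible, because the vertices are the points with nontrivial stabilizer and the numbers of edge orbits differ.

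*The converse.* Two clopen subsets of $\partial F$ *cross* if all four intersections formed from them and their complements are nonempty. Otherwise they are *nested*. A clopen set crosses only finitely many translates of another. We use the standard description of splittings by almost invariant sets (see [SS]):

- The half-spaces of $S$ give a nested family $\mathcal U(S)$ of clopen sets.
- A nonempty proper clopen set that is nested with its translates defines a splitting.
- Two splittings are compatible exactly when their families are mutually nested.

For a clopen set $W$ and $g\ne1$, define the finite sum
$$\chi_W(g)=\sum_{u\in\langle g\rangle\backslash F}\big(1_{uW}(g^{+\infty})-1_{uW}(g^{-\infty})\big).$$
It is additive in $W$. For $W\in\mathcal U(S)$ it counts signed edge crossings, so $\chi_W\ne0$ exactly when $S$ is nonseparating.

Suppose $S_1,S_2$ are incompatible. Choose $U\in\mathcal U(S_1)$ crossed by some $V\in\mathcal U(S_2)$, and take $V$ minimal under inclusion. After replacing $U$ by $U^c$ if necessary, $W=U\cap V$ has $\chi_W\ne0$. By minimality,
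$$V'\in\mathcal U(S_2),\ V'\subsetneq V\quad\Longrightarrow\quad V'\subset U\ \text{ or }\ V'\subset U^c.\tag{3}$$
Hence $W$ is nested with every member of $\mathcal U(S_2)$.

We check that $W$ is nested with $gW$ for $g\ne1$. This is clear if $gV\cap V=\emptyset$, and it follows from (3) if one of $V,gV$ contains the other. In the remaining case $gV^c\subsetneq V$ and $V^c\subsetneq gV$. By (3), some $U_1\in\{U,U^c\}$ misses $gV^c$, and some $U_2\in\{gU,gU^c\}$ misses $V^c$.

Since $U$ crosses $V$, the sets $U_1\cap U_2^c$, $U_1^c\cap U_2^c$ and $U_1^c\cap U_2$ are nonempty. As $U_1,U_2$ are nested, $U_1\cap U_2=\emptyset$. Thus $U_1\cup V^c$ and $U_2\cup gV^c$ are disjoint. The first contains $W$ or $W^c$, and the second contains $gW$ or $gW^c$. So $W$ and $gW$ are nested.

Therefore $W$ defines a nonseparating splitting $S_3$. It is compatible with $S_2$, so $S_3\ne S_1$. A member of $\mathcal U(S_1)$ that crosses $W$ is, up to complement, contained in $U$, and so it crosses $V$. But $U$ crosses $V$ and not $W$. Thus fewer members of $\mathcal U(S_1)$ cross $W$ than cross $V$, and $S_3\ne S_2$.

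There are finitely many $F$-orbits of crossing pairs $(U,V)$. So the construction yields a finite set of splittings, invariant under the common stabilizer. ∎

**Proposition 5.2.** *The map $f_*$ is induced by some $\varphi\in G$, and $D(fo,\varphi o)\le C$ for all $o\in\mathcal R$.*

*Proof.* Say that a subset of $Y$ is *near $S$* if it lies in a finite neighbourhood of $\mathcal R(S)$. Fix $o\in\mathcal R$. Since balls contain finitely many points of $\mathcal R$, a set $\{g_io\}$ is near $S$ exactly when the splittings $g_i^{-1}S$ take finitely many values. This has two standard consequences (compare [MSW]):

- For $\Gamma\le G$, the orbit $\Gamma o$ is near $S$ exactly when $\Gamma S$ is finite.
- A set near both $S_1$ and $S_2$ lies in a finite neighbourhood of $(\mathrm{Stab}(S_1)\cap\mathrm{Stab}(S_2))o$.

By Corollary 4.2, $f$ takes sets near $S$ to sets near $f_*S$. So $\mathcal R(S)$ is near $\bar f_*f_*S$, and Lemma 5.1(a) gives $\bar f_*f_*S=S$. By symmetry, $f_*$ is a bijection.

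By Lemma 5.1(b), $S_1,S_2$ are incompatible exactly when there is a third splitting $S_3$ such that every set near $S_1$ and $S_2$ is near $S_3$. Both $f_*$ and its inverse preserve this condition. Pandit's theorem now gives $\varphi$.

Let $S_1,\dots,S_n$ be dual to the petals of $\varphi o$. Then $fo$ is within $C$ of each $\mathcal R(S_i)$. Among the $g\in G$ such that $go$ is within $2C$ of each $\mathcal R(S_i)$, the tuple $(g^{-1}S_i)$ takes finitely many values. Its stabilizer fixes a rose and is finite, so there are finitely many such $g$. This bounds $D(fo,\varphi o)$. The bound is uniform because $G$ is transitive on $\mathcal R$. ∎

The same argument shows that an element of $G$ at bounded distance from the identity on $\mathcal R$ fixes every nonseparating splitting, and so is trivial. This proves uniqueness in Theorems A and B.

## 6. Rigidity on the thin part

Replace $f$ by $\varphi^{-1}f$. Fix $\delta,\delta'\le1/20$ such that $f(Y_S(\delta))\subset Y_S(\delta')$ for all $S$. They will be chosen small in terms of $n$ and $\rho$, and the constants in the proof of Lemma 6.1 do not depend on them. The chains described after (F4) give the preliminary bound
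$$D(z,fz)\lesssim1+\log(1/\sigma(z)).\tag{4}$$

Let $y\in Y_S(1/20)$, and let $U\subset\partial A$ be a nonempty proper clopen set. Write $\pi_U(y)$ and $\kappa_U(y)$ for the distances from $p(y)$ and $q(y)$ to the convex hull of $U$ in $T_y$. Every branch point lies in the hull of $U$ or of $U^c$. Together with Lemma 2.4 and (F2), this gives
$$\min\{\pi_U(y),\pi_{U^c}(y)\}\le1,\qquad \pi_U(y')\le\Lambda(y,y')\,(\pi_U(y)+25).\tag{5}$$
The same holds for $\kappa$.

**Lemma 6.1.** *Let $x\in Y_S(\delta)$. Let $m,m'\in T_x$ be non-vertex points within $3$ of $p(x),q(x)$ respectively. Let $U\sqcup U^c$ and $V\sqcup V^c$ be the partitions of $\partial A$ that they define, and put $\Pi=\max\{\pi_U,\pi_{U^c},\kappa_V,\kappa_{V^c}\}$. If $\delta,\delta'$ are small enough, then $\Pi(fx)\le C$.*

*Proof.* Write $T=T_x$, with entropy $h$ and systole $\sigma$, and put $N=\lceil e^{h/40}\rceil$. Let $\mathbb T$ be the union of a *positive* and a *negative* rooted $N$-ary tree with their roots identified. Write $|a|$ for depth.

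By Lemma 2.1(c), map $\mathbb T$ into $T$ with its root at $m$, its positive half towards $U$ and its negative half towards $U^c$. Do the same with $m'$ and $V$. Moving the image points to nearest points of $Ap(x)$ and $Aq(x)$ gives a twist $z(w)$ of $x$ for each vertex $w=(a,b)$ of the square complex $\mathbb T\times\mathbb T$. Put $y(w)=fz(w)$. We use the sup metric on vertices.

By (1), there is $K_0$ such that $\Lambda(y(w),y(w'))\le K_0$ whenever $w,w'$ share a square. Put $r_0=26K_0$ and
$$s_1(w)=\begin{cases}+1&\text{if }\pi_{U^c}(y(w))>r_0,\\-1&\text{if }\pi_U(y(w))>r_0,\\0&\text{otherwise.}\end{cases}$$
Define $s_2$ in the same way using $\kappa$ and $V$. By (5), neither function takes both values $\pm1$ on a square. Extend $s=(s_1,s_2)$ bilinearly to a map $\mathbb T\times\mathbb T\to\mathbb R^2$.

Call $w$ *marked* if $\Pi(y(w))\le r_1:=K_0(r_0+25)$. If $s$ vanishes somewhere on a cell, that cell has a vertex with $s_1=0$ and a vertex with $s_2=0$. By (5), all its vertices are then marked.

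By (1) and (5), it suffices to find a marked vertex within bounded distance of the root.

*Step 1: marked vertices are sparse.* We find an integer $r_2\le C$ such that the marked vertices in any ball of radius $R$ split into at most
$$C_R\,\sigma^{-C}\exp(C_R\delta'h)\tag{6}$$
sets of diameter at most $r_2$.

By Proposition 3.1, $h(T_{y(w)})\lesssim h$. So Lemma 2.2 divides the trees $T_{y(w)}$, for marked $w$ in the ball, into at most $\exp(C_R\delta'h)$ classes. Fix one class and a member $T'=T_{y(w_0)}$ of it.

By (4) there is a $\sigma^{-C}$-Lipschitz equivariant map $T'\to T$. The orbit $Am$ is $\sigma$-separated. So, after increasing $C$, at most $\sigma^{-C}$ edges of $T'$ have $m$ in their image. Let $E$ be the convex hull of these edges. Each component of $T'\setminus E$ maps to one side of $m$, so its ends lie all in $U$ or all in $U^c$. A point within a given distance of the hulls of both $U$ and $U^c$ is therefore within that distance of $E$.

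For $y=y(w)$ in the class, choose a $2$-Lipschitz equivariant map $\psi_y:T_y\to T'$. By (F2), $\psi_yp(y)$ is within $2r_1+1$ of both hulls, and hence of $E$. By Lemma 2.4, it is within $C_R$ of $p(y(w_0))$. The tree $E$ is a union of at most $2\sigma^{-C}$ segments. So $\psi_yp(y)$ lies in one of $C_R\sigma^{-C}$ balls of radius $2r_1+2$. The same argument applies to $q$.

Suppose $y,y'$ give the same class and the same two balls. Compose $\psi_y$ with a $2$-Lipschitz equivariant map $T'\to T_{y'}$. By (F3), the composite sends $p(y),q(y)$ to within $C$ of $p(y'),q(y')$. Lemma 2.4, in both directions, gives $D(y,y')\le C$. By (1), the corresponding vertices are within some $r_2$ that does not depend on $R$. This proves (6).

Take $R=r_2+2$. By Lemma 2.1(b), we can choose $\delta'$ and then $\delta$ so small that (6) is less than $N$. Let $\Sigma$ be a maximal set of marked vertices with pairwise distances greater than $r_2$. Every ball of radius $r_2+2$ contains fewer than $N$ points of $\Sigma$.

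*Step 2: loops can be pushed outwards.* This is the ascending link argument of Bestvina and Brady [BB]. Call a vertex *good* if its distance from $\Sigma$ exceeds $r_2$. Let $\Omega$ be the union of the cells all of whose vertices are good. Good vertices are unmarked, so $s$ does not vanish on $\Omega$.

Let $w=(a,b)$ be good. Choose a child $a^+$ of $a$ whose subtree contains no first coordinate of a point of $\Sigma$ within $r_2+2$ of $w$. Choose $b^+$ similarly.

Suppose $b'$ is $b$ or a child of $b$, and $(a,b')$ is good. Then $(a^+,b')$ is good. Indeed, distances to the points of $\Sigma$ in that ball do not decrease, and the other points are too far away. The symmetric statement holds for $b^+$.

So every ascending edge of $\Omega$ at $w$ spans a square of $\Omega$ with the edge to $(a^+,b)$ or the edge to $(a,b^+)$. These two edges also span a square of $\Omega$. Thus any two ascending edges at $w$ are joined by a chain of ascending squares in $\Omega$.

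Given an edge loop in $\Omega$, push it across such chains at each vertex where $|a|+|b|$ is minimal. This raises the minimum, and repeating makes the minimum as large as we like. If the loop avoids the root, so does the homotopy.

*Step 3: winding number.* Suppose the root is more than $r_2+1$ from $\Sigma$. Let $I\subset\mathbb T$ be the path from a negative to a positive child of the root. Then $I\times I\subset\Omega$, so $s$ has winding number $0$ on its boundary $\gamma$.

Let $s^0$ be the bilinear extension of $(\operatorname{sign}a,\operatorname{sign}b)$. It vanishes only at the root, and it has winding number $\pm1$ on $\gamma$. Push $\gamma$ far out by Step 2. Neither winding number changes.

If $a$ is positive, then $\pi_{U^c}(z(a,b))\ge|a|-1$. By (4) and (5), it follows that $s_1(a,b)=+1$ once $|a|$ exceeds a bound that may depend on $x$ but not on $b$. The corresponding statements hold for negative $a$ and for $s_2$. So on each edge of the pushed loop, $s$ and $s^0$ share a constant nonzero coordinate. Their straight-line homotopy avoids $0$, and their winding numbers agree. This is a contradiction. ∎

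**Proof of Theorem A.** Let $x\in Y_S(\delta)$ and $v=v(T_x)$. Let $\psi:T_x\to T_{fx}$ be an optimal map, with Lipschitz constant $K$. By (F1), $\psi$ multiplies distances by $K$ along some axis. We may assume that this axis passes within $v$ of $p(x)$.

Choose non-vertex points $m_1,m_2$ on the axis, at distance one from each other and within $3$ of $p(x)$. Let $U_i$ be the set of ends beyond $m_i$, as seen from the other point. By (F2), every ray from $\psi m_1$ to $U_2$ passes within $Kv$ of $\psi m_2$, and symmetrically. So the hulls of $U_1$ and $U_2$ in $T_{fx}$ are at least $K(1-2v)$ apart. By Lemma 6.1, both come within $C$ of $p(fx)$. Hence $K\lesssim1$.

Next let $m$ and $U$ be as in Lemma 6.1. Every line in $T_{fx}$ from $U$ to $U^c$ meets the closed ball of radius $Kv$ about $\psi m$. So no component of the complement of this ball meets both hulls. By Lemma 6.1, $p(fx)$ is within $Kv+C$ of $\psi m$, and hence at bounded distance from $\psi p(x)$. The same holds for $q$. Lemma 2.4 now gives $d(x,fx)\le C$.

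The cusps are coarsely dense in $Y$, so this bound holds for all $x\in Y$. Applying it to $\bar f$ at the point $fx$ gives $d(fx,x)\le C$. ∎

## 7. The full Outer space and its completion

We use the asymmetry of $d$ to recognize $Y$ inside $X$.

**Lemma 7.1.** *If $x\in X$ has a nonseparating edge $e$ of length at least $\lambda$, then $D(x,Y)\le C_\lambda$.*

*Proof.* Sliding an end of an edge along another edge that is no longer changes length functions by a factor at most two. We claim that boundedly many such slides turn any connected graph into one with two vertices $p,q$ that are separated by every separating edge. The bound depends on the number of edges.

Remove the longest edge and apply induction to the components. If there is one component, slide the ends of the removed edge to $p$ and $q$. If there are two, slide its ends to $q_1$ and $p_2$, and use the pair $p_1,q_2$. This proves the claim.

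Apply the claim to $x\setminus e$, and then slide the ends of $e$ to $p$ and $q$. The result lies in $Y$. ∎

**Proposition 7.2.** *A $\rho$-equivalence of $(X,d)$ sends $Y$ into the $C$-neighbourhood of $Y$ for $D$.*

*Proof.* For sequences $w=(w_k)$ and $w'=(w'_k)$ in $X$, write $w\sim w'$ if $D(w_k,w_k')$ is bounded. Say that they *$K$-meet* if, for all large $k$, some $u_k\in X$ satisfies $\Lambda(w_k,u_k)\le K$ and $\Lambda(w'_k,u_k)\le K$.

Up to multiplying $K$ by $3n$, we may equivalently ask for $u_k$ to be a splitting. In one direction, use the longest edge. In the other, approximate the splitting by points of $X$ and use (F1).

Consider two properties of a sequence $x$.

(I) For some $K$, every $w\sim x$ $K$-meets $x$.

(II) For every $K$, there are $w,w'\sim x$ that do not $K$-meet.

Both are preserved when a sequence of $\rho$-equivalences is applied term by term.

*If $x_k\in Y_S(\delta_k)$ with $\delta_k\to0$, then (I) and (II) hold.* Let $w\sim x$. By Lemma 2.5, for large $k$ the graph $w_k$ has an edge of length at least $1/3$ dual either to $S$ or to a separating splitting $P=A*\langle t\rangle$. Since $\ell_P\le2\ell_S\le4\ell_{x_k}$, property (I) holds.

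For (II), slide the long edge of $x_k$ to make it a loop, representing $t_k$. Replace this loop by a separating edge followed by a circle of fixed length $\eta$. This gives $w\sim x$. Construct $w'\sim x$ in the same way using $t_ka_k$, where $1\ne a_k\in A$ is a loop of length at most $2\delta_k$.

Suppose a splitting $u_k$ shows that $w,w'$ $K$-meet. If $\eta$ is small in terms of $K$ and $k$ is large, then by (F5) the group $A$ and the elements $t_k$ and $t_ka_k$ are all elliptic in $u_k$. But $A$ and $t_k$ generate $F$, so they fix different vertices. As edge stabilizers are trivial, $t_ka_k$ is then hyperbolic. This contradiction proves (II).

*If the $y_k$ have a fixed marked graph, their edge lengths converge, and all nonseparating edge lengths tend to zero, then (I) or (II) fails.* Call an edge long if its limiting length is positive.

Suppose there is just one long edge, dual to $P$. For any $w\sim y$, (F5) shows that the longest edge of $w_k$ is eventually dual to $P$. So (II) fails.

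Otherwise take two long edges $e_1,e_2$. They give $F=B_1*B_2*B_3$ with nontrivial factors, where $e_1$ is dual to $P=B_1*(B_2*B_3)$. Choose $1\ne b_i\in B_i$. Let $\Phi_j$ fix $B_1*B_2$ and conjugate $B_3$ by $(b_1b_2)^j$. Both $\Phi_j$ and its inverse are represented by inserting a fixed loop into the long edge $e_2$, so $\Phi_jy\sim y$.

Let $y^\eta$ be obtained from $y$ by scaling all edges except $e_1$ by $\eta$ and renormalizing. Then $\Phi_jy^\eta\sim y$. Suppose a splitting $u_k$ shows that these two sequences $K$-meet. If $\eta$ is small in terms of $K$, then $u_k=\Phi_jP$ by (F5). Counting syllables gives
$$4j-2\le\ell_{\Phi_jP}(b_1b_3)\le K\,\ell_{y_k}(b_1b_3).$$
The right side is bounded independently of $j$ and $k$. So (I) fails.

Now suppose the proposition is false. There are $\rho$-equivalences $f_k$ and points $x_k\in Y$ with $D(f_kx_k,Y)\to\infty$. Move $x_k$ into a cusp with parameter $\delta_k$, where $\delta_k\to0$ so slowly that this remains true. By Lemma 7.1, all nonseparating edge lengths of $y_k=f_kx_k$ tend to zero. After composing with elements of $G$ and passing to a subsequence, the two italicized statements contradict each other. ∎

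**Proof of Theorem B.** Let $f$ be a $\rho$-equivalence of $(X,d)$. By Proposition 7.2, applied to $f$ and $\bar f$, it induces an equivalence of $(Y,D)$ with control depending only on $n$ and $\rho$. By Theorem A, after composing with an element of $G$, we have $D(y,fy)\le C$ on $Y$.

Let $x\in X$, and let $a$ be a candidate of $x$. As in [Ho], we test its length with a rose. It crosses some nonseparating edge exactly once. Take the basis defined by a maximal tree avoiding that edge, based at a vertex of $a$, and replace the generator of that edge by $a$. The result is a basis of loops of length at most two.

Let $y\in Y$ be the rose on this basis in which the petal $a$ has length $\ell_x(a)$ and the others have length one, rescaled to volume one. Then $\Lambda(y,x)\le C$ and $\ell_y(a)\le\ell_x(a)$. Hence
$$\ell_{fx}(a)\le\Lambda(fy,fx)\,\Lambda(y,fy)\,\ell_y(a)\le C\ell_x(a).$$
By (F1), $d(x,fx)\le C$. Applying this to $\bar f$ at $fx$ gives $D(x,fx)\le C$.

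For $\hat X$ we use two facts from [AK]. The distance is given by the same formula in terms of length functions. And every $T\in\hat X$ is the limit of points $x_k\in X$ with $d(x_k,T)\to0$ and $\ell_{x_k}\to\ell_T$.

In particular, $d(x,T)<\infty$ for all $x\in X$ and $T\in\hat X$. Conversely, if $d(T,x)<\infty$ for some $x\in X$, then translation lengths in $T$ are bounded below, so $T\in X$. Thus $X$ is the set of points from which all distances are finite. Every $\rho$-equivalence $f$ of $\hat X$ therefore preserves $X$.

Normalize $f$ to be within $C$ of the identity on $X$. For large $k$,
$$d(x_k,fT)\le d(x_k,fx_k)+d(fx_k,fT)\le C+\rho(1).$$
Passing to the limit in length functions gives $d(T,fT)\le C+\rho(1)$. The reverse bound follows by using $\bar f$. ∎

## 8. Proof of Theorem C

Call $x\in X$ *special* if it has a separating edge with a circle of length $e^{-s}$ on one side and a graph of volume $e^{-a}$ on the other, where $a,s>2$. This edge is longer than $1/2$, so it is unique. For special $x$ put
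$$\theta(x)=\min\{a-2,\ s-2\},\qquad\bar\theta(x)=\min\{a-2,\ (s-2)/2\}.$$
Let $f$ replace $s$ by $s+\theta$, and let $\bar f$ replace $s$ by $s-\bar\theta$. In both cases the separating edge is adjusted to keep the volume one. At all other points, put $\theta=\bar\theta=0$ and let both maps be the identity. Then $f$ and $\bar f$ are inverse bijections, and
$$\theta(x)\le D(x,fx)\le\theta(x)+1.$$

Let $R=D(x,x')$, and let $C_0$ be large in terms of $n$. If $\theta(x)$ and $\theta(x')$ are both at most $R+C_0$, then $D(fx,fx')\le3R+C$.

Otherwise, say $\theta(x)>R+C_0$. By (F5), the longest edge of $x'$ is dual to the same splitting as that of $x$. By (F1), the volumes of the corresponding sides differ by factors at most $e^R$. So $x'$ is special and $|\theta(x)-\theta(x')|\le R$. The circles of $fx$ and $fx'$ thus have lengths within a factor $e^{2R}$. Take $H$ to be the side of rank $n-1$. Applying Lemma 2.4(a) to $x,x'$ and then Lemma 2.4(b) to $fx,fx'$ gives $D(fx,fx')\le2R+C$.

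The same argument applies to $\bar f$, so $f$ is a quasi-isometry of $(X,D)$. It is the identity on $Y$, so the only element of $G$ that could be at bounded distance from it is the identity. But $\theta$ is unbounded. ∎
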